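# First Fit Bin Packing and FCFS Matching Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three online policies for packing i.i.d. items into bins of capacity one: First Fit, Best Fit and Random Fit. Experiments from the early 1980s led to the conjecture that First Fit and Best Fit waste a positive fraction of the space when sizes are uniform on $(0,u]$, for every $u<1$. Kenyon and Mitzenmacher proved this for Best Fit with $0.66\le u<2/3$. We prove it for all three policies and all $0<u<1$, together with its analogue for discrete uniform sizes. The result extends to every bounded nonincreasing density except the uniform density on $(0,1]$.

The packing can be viewed as a first come first served (FCFS) matching queue, in the sense of Adan, Kleiner, Righter and Weiss, with feedback. Balancing arrivals and departures shows that arbitrarily many bins are in service at once. Their feedback then violates the stability condition for the nearly full bins.

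## 1. Introduction

Items with i.i.d. sizes $x^1,x^2,\ldots\in(0,1]$ arrive one at a time and are packed into bins of capacity one. The *gap* of a bin is its unused capacity. Before each arrival the existing bins are arranged in a list. The item enters the first bin on the list in which it fits, and opens a bin if there is none. The three policies differ only in the list:

- *First Fit:* the bins are listed from oldest to youngest.
- *Best Fit:* the bins are listed by increasing gap, with ties broken by age.
- *Random Fit:* the list is a fresh, uniformly random permutation.

The *waste* $W_n$ is the sum of the gaps after $n$ items. The standard test distributions are $U(0,u]$, uniform on $(0,u]$, and $U\{j,k\}$, uniform on $\{1/k,\ldots,j/k\}$ with $j<k$. For both, an optimal packing has expected waste $o(n)$ [10, 14, 4].

Under $U(0,1]$ the expected waste is $\Theta(n^{2/3})$ for First Fit and $\Theta(n^{1/2}\log^{3/4}n)$ for Best Fit [15, 13, 7]. For $u<1$, the experiments of Bentley et al. [3] pointed instead to linear waste; the survey [5] discusses this conjecture.

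In the discrete case, Coffman, Johnson, Shor and Weber [6] gave computer proofs of linear waste for Best Fit under $U\{8,11\}$ and $U\{9,12\}$. Linear waste was conjectured for all large $k$ when $j/k$ tends to a limit in $(0,1)$; see [6, 11]. Under $U\{k-2,k\}$, however, all three policies have bounded expected waste [12, 2].

To our knowledge, the strongest earlier result on these conjectures is the following, and linear waste of First Fit under $U(0,u]$ had not been proved for any $u$.

**Theorem 1.1** (Kenyon and Mitzenmacher [11]). *Let $0.66\le u<2/3$. Best Fit has linear expected waste under $U(0,u]$, and under $U\{j,k\}$ with $j=uk$ and $k$ sufficiently large.*

We obtain the following results for all three policies:

- The expected waste is linear under $U(0,u]$ for every $0<u<1$.
- It is linear under $U\{j,k\}$ when $k$ is large and $j/k$ is bounded away from $0$ and $1$.
- It is linear under every bounded nonincreasing density other than that of $U(0,1]$, and under all sufficiently close distributions.

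We view First Fit as a variant of the matching queue of Adan, Kleiner, Righter and Weiss [1]. As in their model, a waiting customer can be regarded as being in service whenever some arriving server would choose it, and our balance argument resembles their equality of arrival and departure rates for each type. We do not use their product form, since our queue has feedback.

Three other ideas have precedents. Shor [15] analyzed First Fit and Best Fit through matchings. Locating the waste in the nearly full bins follows [6, 11]. Treating very long queues as infinite is in the spirit of the induced chains of Malyshev and Menshikov [8].

Section 2 relates packing to matching, and Section 3 states the results. Section 4 locates the level below which gaps are always available. Section 5 studies the gaps just above that level and finishes the proof. Two lemmas are proved in the appendices.

### Notation

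For a distribution $\mu$ on $(0,1]$, let $\bar x(\mu)$ be its mean, and put
$$d(\mu,\nu)=\sup_x|\mu(0,x]-\nu(0,x]|.$$
The length of an interval $I$ is $|I|$. Step $t$ packs item $x^t$, and time $t$ is the moment after step $t$.

The number of bins at time $t$ is $B_t$, so $W_t=B_t-\sum_{s\le t}x^s$. The number of bins with gap at least $g$ is $Z_t(g)$. It changes by at most one per step, and $Z_t(1)=0$.

## 2. The Packing Models as Matching Queues

### 2.1 The FCFS matching queue

In the model of [1], customers of type $c$ arrive in a Poisson stream of rate $\lambda_c$ and wait. Servers arrive in independent Poisson streams. Each takes the oldest compatible customer, or is lost.

Write $\mathcal S(C)$ for the server types compatible with a set $C$ of customer types, and $\mu_S$ for the total rate of a set $S$ of server types. By [1, Theorem 2.1], the queue is stable exactly when
$$\lambda_C<\mu_{\mathcal S(C)}\qquad\text{for every nonempty }C. \tag{1}$$

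In state $(c^1,\ldots,c^L)$, customer $\ell$ leaves at rate $\mu_{\mathcal S(c^\ell)\setminus\mathcal S(\{c^1,\ldots,c^{\ell-1}\})}$. We say that it is *in service* if this rate is positive. The term is literal in the redundancy system of Gardner et al. [9], which has the same sample paths [1, Theorem 3.1].

**Proposition 1.** *In the stationary matching queue, the mean number of customers in service is at least $\sum_c\lambda_c/\mu_{\mathcal S(c)}$.*

*Proof.* Type $c$ departs at mean rate $\lambda_c$ [1, Theorem 7.1]. Its instantaneous departure rate is at most $\mu_{\mathcal S(c)}$, and is zero unless a customer of that type is in service. That event therefore has probability at least $\lambda_c/\mu_{\mathcal S(c)}$. Sum over $c$. ∎

For example, take types $1,\ldots,M$, with server $s$ compatible with customer $c$ when $s\le c$. Let every server rate be $1$ and every customer rate be $\lambda<1$. The queue is stable, yet the mean number in service is at least $\lambda\log M$. Proposition 3 below establishes the corresponding fact for bin packing.

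### 2.2 Bins as customers

Regard a bin as a customer whose type is its gap, and an item as a server compatible with all gaps at least as large as itself. First Fit is then FCFS matching with two kinds of feedback. A served customer keeps its place and takes a smaller type, and a lost server creates a customer. The other two policies reorder the queue.

The *service interval* of a bin at time $t$ is the set of sizes that would enter it at step $t+1$, given the list for that step. For a bin with gap $g$ this set is $(g^-,g]$, where $g^-$ is the largest gap preceding it on the list, or $0$ if there is none. It is empty if $g^-\ge g$. Distinct bins have disjoint service intervals.

Fix $0<y\le v$. Let $N_t$ count the bins that have gap at most $v$ and a service interval of length at least $y$. Each such bin feeds the class of gaps $[y/2,y)$. When there are many of them, that class violates the analogue of (1).

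**Lemma 1.** *Suppose the size distribution $\nu$ satisfies $\nu(0,y]\le\beta y$, and $\nu(I)\ge\alpha|I|$ for every interval $I\subset(0,v]$ of length $y/2$. Then*
$$EW_n\ \ge\ \frac{y^2}{2}\sum_{t=0}^{n-1}\Big(\frac\alpha2EN_t-\beta\Big).$$

*Proof.* Let $V_t$ count the bins with gap in $[y/2,y)$. A bin counted by $N_t$ has gap $g\ge y$, so it is not counted by $V_t$. An item in $(g-y,g-y/2]$ enters this bin and increases $V_t$ by one. These intervals are disjoint for distinct bins.

A decrease of $V_t$ is by one, and requires an item smaller than $y$. Hence
$$E(V_{t+1}-V_t)\ge\frac{\alpha y}{2}EN_t-\beta y.$$
Sum over $t$ and use $W_n\ge yV_n/2$. ∎

## 3. Linear Waste

**Definition 1.** A distribution $\mu$ is *regular* if, for some $u\le1$, it is concentrated on $(0,u]$ and has a bounded density $f$ with $\inf_{(0,v]}f>0$ for every $v<u$.

A bin holds at most $r$ items larger than $1/(r+1)$. Every packing therefore uses, in expectation, at least $h(\mu)$ bins per item, where
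$$h(\mu)=\max_{r\ge1}\ \frac1r\,\mu\Big(\frac1{r+1},1\Big].$$

**Theorem 3.1.** *Let $\mu$ be regular, with $h(\mu)\ne\bar x(\mu)$. There is $\delta>0$ such that, for every size distribution $\nu$ with $d(\mu,\nu)\le\delta$, each of First Fit, Best Fit and Random Fit satisfies*
$$EW_n\ge\delta n\qquad\text{for all }n\ge1/\delta.$$

If $h(\mu)>\bar x(\mu)$, the counting bound gives $EW_n\ge(h(\mu)-\bar x(\mu)-2\delta)n$, which suffices. The case $h(\mu)<\bar x(\mu)$ is proved in Sections 4 and 5.

**Corollary 1.** *The conclusion of Theorem 3.1 holds for every $\mu\ne U(0,1]$ with a bounded nonincreasing density. In particular, it holds for $U(0,u]$ for every $0<u<1$.*

*Proof.* Such a $\mu$ is regular, and is a mixture of the distributions $U(0,w]$, $0<w\le1$. For each $r\ge1$,
$$\frac w2-\frac1{rw}\Big(w-\frac1{r+1}\Big)=\frac1{2rw}\Big[r\Big(w-\frac1r\Big)^2+\frac{r-1}{r(r+1)}\Big].$$
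This is positive unless $r=w=1$, when it is zero. So under $U(0,w]$ the $r$th term in the definition of $h$ is smaller than the mean $w/2$, apart from that one case of equality.

Mixing over $w$, every term for $\mu$ is smaller than $\bar x(\mu)$. The terms tend to zero, so $h(\mu)<\bar x(\mu)$. ∎

**Corollary 2.** *For each $\varepsilon\in(0,1/2)$ there are $k_0$ and $\delta>0$ with the following property. If $k\ge k_0$ and $\varepsilon k\le j\le(1-\varepsilon)k$, then under $U\{j,k\}$ all three policies satisfy $EW_n\ge\delta n$ for $n\ge1/\delta$.*

*Proof.* The family $\{U(0,u]:\varepsilon\le u\le1-\varepsilon\}$ is compact in the metric $d$. Cover it by finitely many balls, each with half the radius that Corollary 1 provides at its center. Since $d(U\{j,k\},U(0,j/k])\le1/j$, for large $k$ the distribution $U\{j,k\}$ lies in one of the corresponding balls of full radius. ∎

For nonincreasing densities [10, 14] and for $U\{j,k\}$ [4], the optimal expected waste is $o(n)$. In both corollaries, therefore, the ratio of the expected number of bins to the expected optimum has lower limit strictly greater than one.

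**Remark.** The example $U(0,1]$ shows that the hypothesis $h(\mu)\ne\bar x(\mu)$ cannot simply be dropped. The proof uses compactness and gives no numerical value of $\delta$. It does not treat the discrete regimes $j/k\to0$ and $j/k\to1$.

## 4. The Saturation Level

Assume that $h(\mu)<\bar x(\mu)$ and that Theorem 3.1 fails for one of the policies. Then there are size distributions $\nu_i$ and horizons $n_i$ with
$$d(\mu,\nu_i)\to0,\qquad n_i\to\infty,\qquad EW_{n_i}/n_i\to0. \tag{2}$$
We usually suppress the index $i$, and we let the packing continue beyond time $n$.

Let $\tau$ be uniform on $\{0,\ldots,n-1\}$ and independent of the packing process. The laws of the state, including the list, at times $\tau$ and $\tau+s$ differ by at most $s/n$ in total variation.

Consider the array $(Z_\tau(g))$, indexed by the dyadic rationals $g\in(0,1]$. It takes values in a countable product of copies of the compact space $\{0,1,\ldots,\infty\}$. After passing to a subsequence, it converges in law to an array $(Z(g))$ that is nonincreasing in $g$.

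**Definition 2.** The *saturation level* is the random variable
$$m=\sup\{g:Z(g)=\infty\}.$$
Here and below, the supremum or maximum of the empty set is $0$.

### 4.1 Observing the level in a window

Fix $\eta=2^{-q}$ with $q\ge1$, and the grid $G=\{\eta,2\eta,\ldots,1\}$. For an integer $T\ge1$ define
$$a_t=\max\{g\in G:Z_t(g)>2T\},\qquad Y_t=Z_t(a_t+\eta)\le2T.$$
The corresponding quantities for the limiting array are
$$a_*=\max\{g\in G:Z(g)=\infty\},\qquad Y_*=Z(a_*+\eta).$$
They satisfy $a_*\le m\le a_*+\eta$ and $Y_*<\infty$.

The *window* consists of steps $\tau+1,\ldots,\tau+T$. A bin is *new* if it is opened in the window. We write $a=a_\tau$ and $b=a+\eta$, and define the event
$$\Omega=\{Z_\tau(g)\notin[T,3T]\text{ for all }g\in G\}.$$

From now on, $o(1)$ denotes a quantity that vanishes when first $i\to\infty$ and then $T\to\infty$, with all other parameters fixed. We write $o(T)$ for $T\cdot o(1)$.

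**Lemma 2.**

(i) *$P(\Omega)=1-o(1)$. On $\Omega$ we have $a_t=a$ for $\tau\le t\le\tau+T$.*

(ii) *Fix a dyadic $\theta\in(0,1]$, an integer $K$ and a bounded function $\phi$. Uniformly in $0\le s\le T$,*
$$E\phi\big(a_{\tau+s},Y_{\tau+s},\mathbf 1\{Z_{\tau+s}(\theta)\le K\}\big)=E\phi\big(a_*,Y_*,\mathbf 1\{Z(\theta)\le K\}\big)+o(1).$$

(iii) *Uniformly in $0\le s\le T$, we have $EY_{\tau+s}=o(T)$.*

The proof is in Appendix A.

The many bins with gap in $[a,b)$ keep small items away from the new bins with larger gaps. Call a step of the window *exposed* if $a>0$ and some new bin with gap at least $b$ is not preceded, on the list for that step, by a bin with gap in $[a,b)$. Let $X$ be the number of exposed steps.

**Lemma 3.** *We have $E[X;\Omega]=o(T)$. Moreover, on $\Omega$:*

(i) *every item that opens a bin in the window is larger than $a$;*

(ii) *at a step that is not exposed, every new bin with gap at least $b$ has its service interval inside $(a,1]$.*

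*Proof.* If $a=0$, then $X=0$ and both assertions are trivial. Suppose $a>0$. On $\Omega$, more than $2T$ bins have gap in $[a,b)$ at time $\tau$. At least one of them receives no item in the window, which gives (i). Assertion (ii) follows from the definition of an exposed step.

The untouched bin is older than every new bin, and its gap is less than $b$. Hence $X=0$ on $\Omega$ under First Fit and Best Fit.

Under Random Fit, consider the $Z_t(a)>2T$ bins with gap at least $a$. Step $t+1$ can be exposed only if the first of them on the list is one of the $Y_t$ bins with gap at least $b$. This has conditional probability at most $Y_t/(2T)$. Sum over the window and apply Lemma 2(iii). ∎

### 4.2 The rate at which bins are opened

For $z\in[0,1]$, let $\kappa(z)$ be the smallest positive integer $r$ with $ru>1-z$. This function is nonincreasing.

**Proposition 2.** *The saturation level satisfies*
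$$\bar x(\mu)\le E\,\frac{\mu(m,1]}{\kappa(m)}.$$

*Proof.* Work on $\Omega$. At most $Y_{\tau+T}$ new bins have gap at least $b$ at the end of the window. At most $X$ new bins receive an item at an exposed step.

Take any other new bin, and consider the items it receives up to and including the step at which its gap first falls below $b$. By Lemma 3 they are all larger than $a$. Their total exceeds $1-b$.

If there are fewer than $\kappa(a)$ of these items, then $\kappa(a)\ge2$. Since $(\kappa(a)-1)u\le1-a$, one of them then exceeds
$$\frac{1-b}{\kappa(a)-1}\ge u-\eta.$$
Counting only items in the window, we obtain
$$B_{\tau+T}-B_\tau\le\frac{\#\{\text{items}>a\}}{\kappa(a)}+\#\{\text{items}>u-\eta\}+X+Y_{\tau+T}.$$

Off $\Omega$ the left side is at most $T$. Also, since the number of bins is at least the total size of the items,
$$E(B_{\tau+T}-B_\tau)=\frac1n\sum_{s=0}^{T-1}E(B_{n+s}-B_s)\ge T\Big(\bar x(\nu)-\frac Tn\Big).$$

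The items in the window are independent of $a$. Take expectations, divide by $T$, and pass to the limit using Lemmas 2 and 3. This gives
$$\bar x(\mu)\le E\,\frac{\mu(a_*,1]}{\kappa(a_*)}+\eta\sup f\le E\,\frac{\mu(m,1]}{\kappa(m)}+2\eta\sup f.$$
The law of $m$ does not depend on $\eta$, so we may let $\eta\to0$. ∎

**Corollary 3.** *There are a point $m_0$ in the support of the law of $m$ and an integer $r\ge1$ such that*
$$m_0<\frac{1-m_0}{r}<u. \tag{3}$$

*Proof.* On the event $m\ge1/(\kappa(m)+1)$ we have $\mu(m,1]/\kappa(m)\le h(\mu)<\bar x(\mu)$. By Proposition 2, the complementary event has positive probability. On it,
$$\kappa(m)\,m<1-m<\kappa(m)\,u.$$
So for some $r$ the set of points satisfying (3) has positive probability under the law of $m$, and hence meets its support. ∎

## 5. Balance above the Saturation Level

By (3), a bin holding $r$ items, each larger than the saturation level, can be left with a gap just above that level. Such a bin receives only items from a very short interval. This will let us repeat the argument of Proposition 1.

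### 5.1 Arrivals just above the level

Put $x_0=(1-m_0)/r$. Choose $\gamma$ with
$$0<5\gamma<\min(x_0-m_0,\ u-x_0),$$
and a dyadic $\theta\in(m_0+\gamma,\ m_0+2\gamma)$. If $|m-m_0|<\gamma$, then $Z(\theta)<\infty$. We can therefore fix an integer $K$ such that
$$p:=P\big(|m-m_0|<\gamma,\ Z(\theta)\le K\big)>0. \tag{4}$$

Let $v=x_0+2\gamma<u$, and put $\alpha=\frac12\inf_{(0,v]}f$ and $\beta=2\sup f$. Every interval satisfies $|\nu(I)-\mu(I)|\le2d(\mu,\nu)$. Hence, for any fixed positive lower bound on $|I|$ and all large $i$,
$$\nu(I)\le\beta|I|,\qquad\text{and}\qquad\nu(I)\ge\alpha|I|\ \text{ if }I\subset(0,v]. \tag{5}$$

**Lemma 4.** *There are an integer $R$ and a constant $c>0$, not depending on $\eta$, such that the following holds for each $\eta$ and all large $i$.*

*Let $C\subset(m_0-\gamma,m_0+2\gamma)\cap(0,1)$ be an interval of length at least $\eta$. Start from any packing with at most $K$ bins of gap at least $\theta$. With probability at least $c|C|$, within the next $R$ steps a bin is opened and its gap takes a value in $C$.*

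The proof is in Appendix B.

### 5.2 The number of bins in service

Put $c_1=pc/R$.

**Proposition 3.** *For every integer $J\ge1$ there is $y\in(0,v]$ such that the count $N_t$ of Section 2.2 satisfies*
$$\liminf_{i\to\infty}EN_\tau\ge\frac{Jc_1}{4\beta}.$$

*Proof.* Choose $\eta$ with $2^J\eta\le\gamma$. Since $Y_*$ is finite, we can then choose $y\in(0,\eta]$ with
$$E\min(1,\beta yY_*)\le c_1\eta/2. \tag{6}$$
Define
$$\Omega'=\Omega\cap\{m_0-\gamma-\eta<a<m_0+\gamma\}.$$
This event is determined at time $\tau$. On it, the $J$ disjoint classes of gaps
$$C_\ell=[a+2^\ell\eta,\ a+2^{\ell+1}\eta),\qquad\ell=0,\ldots,J-1,$$
lie in $(m_0-\gamma,m_0+2\gamma)\cap[b,v]$.

Let $A_\ell$ count the steps of the window whose item goes into a new bin, possibly opening it, and leaves it with gap in $C_\ell$. Let $D_\ell$ count the steps whose item goes into a new bin that had gap in $C_\ell$ just before the step.

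*Arrivals.* By (4), Lemma 2 and the inequalities $a_*\le m\le a_*+\eta$, we have, uniformly in $0\le s\le T$,
$$P\big(\Omega',\ Z_{\tau+s}(\theta)\le K\big)\ge p-o(1).$$
Apply Lemma 4 at each time $\tau+s$ with $0\le s\le T-R$. Any one step counted by $A_\ell$ lies within the next $R$ steps of at most $R$ of these times. Therefore
$$E[A_\ell;\Omega']\ge c_12^\ell\eta\,T-o(T).$$

*Balance.* After a step counted by $A_\ell$, the next item to enter that bin is counted by $D_\ell$, if it arrives within the window. Otherwise the bin ends the window with gap at least $b$. Thus $D_\ell\ge A_\ell-Y_{\tau+T}$ on $\Omega'$, and Lemma 2(iii) gives
$$E[D_\ell;\Omega']\ge c_12^\ell\eta\,T-o(T). \tag{7}$$

*Departures.* Let $S_{\ell,t}$ be the event that, at time $t$, some new bin with gap in $C_\ell$ has a service interval of length at least $y$.

Suppose that $\Omega'$ holds and that step $t+1$ is not exposed. By Lemma 3, the service intervals of the new bins with gap in $C_\ell$ all lie in $(a,a+2^{\ell+1}\eta)$. There are at most $Y_t$ of them, and off $S_{\ell,t}$ each is shorter than $y$.

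By (5), given the past and the current list, this step is counted by $D_\ell$ with probability at most
$$\beta2^{\ell+1}\eta\,\mathbf 1_{S_{\ell,t}}+\min(1,\beta yY_t).$$
Sum over the window and add the exposed steps. Lemma 2(ii), Lemma 3 and (6) give
$$E[D_\ell;\Omega']\le\beta2^{\ell+1}\eta\sum_{s=0}^{T-1}P(\Omega'\cap S_{\ell,\tau+s})+\frac{c_1\eta}{2}\,T+o(T). \tag{8}$$

Comparing (7) and (8), we find for each $\ell$ that
$$\frac1T\sum_{s=0}^{T-1}P(\Omega'\cap S_{\ell,\tau+s})\ge\frac{c_1}{4\beta}-o(1).$$

On $\Omega'$ the classes are disjoint and lie below $v$, so $N_t\ge\sum_\ell\mathbf 1_{S_{\ell,t}}$. Also $N_t\le1/y$, so $|EN_{\tau+s}-EN_\tau|\le T/(ny)$. Summing over $\ell$ yields
$$EN_\tau\ge\frac{Jc_1}{4\beta}-o(1).$$
The left side does not depend on $T$, and the proposition follows. ∎

*End of proof of Theorem 3.1.* The constants $\alpha$, $\beta$ and $c_1$ do not depend on $J$. Take $J\ge16\beta^2/(\alpha c_1)$, and take $y$ from Proposition 3. Then $\liminf_iEN_\tau\ge4\beta/\alpha$.

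By (5), Lemma 1 applies for all large $i$. It gives
$$\liminf_{i\to\infty}\frac{EW_{n_i}}{n_i}\ge\frac{y^2}{2}\Big(\frac\alpha2\cdot\frac{4\beta}{\alpha}-\beta\Big)=\frac{\beta y^2}{2}>0.$$
This contradicts (2). ∎

## Appendix A. Approximation of the Saturation Level

*Proof of Lemma 2.* (i) For fixed $T$, the probability of the complement of $\Omega$ converges, as $i\to\infty$, to
$$P\big(T\le Z(g)\le3T\text{ for some }g\in G\big).$$
Since $G$ is finite, this tends to zero as $T\to\infty$.

On $\Omega$, each $Z_\tau(g)$ with $g\in G$ is below $T$ or above $3T$. It changes by at most $T$ during the window, so it stays on the same side of $2T$. Hence $a_t$ is constant in the window.

(ii) Replacing $\tau+s$ by $\tau$ changes the expectation by at most $2T\sup|\phi|/n$.

For fixed $T$, the argument of $\phi$ depends only on $\min(Z_\tau(g),2T+1)$ for $g\in G$, and on whether $Z_\tau(\theta)\le K$. It is therefore a locally constant function of the array. As $i\to\infty$, the expectation converges to that of the same function of $(Z(g))$.

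Once $2T$ exceeds every finite value among the $Z(g)$, $g\in G$, this function equals $\phi(a_*,Y_*,\mathbf 1\{Z(\theta)\le K\})$. Bounded convergence as $T\to\infty$ completes the argument.

(iii) Fix $\varepsilon>0$. For $T\ge1/\varepsilon$ we have $Y_t/(2T)\le\min(1,\varepsilon Y_t)$. By (ii),
$$\frac{EY_{\tau+s}}{2T}\le E\min(1,\varepsilon Y_*)+o(1).$$
Since $Y_*$ is finite, the first term on the right tends to zero with $\varepsilon$. ∎

## Appendix B. Creating a Prescribed Gap

*Proof of Lemma 4.* We describe a way for the event to occur, in three stages. The only property of the policy that we use is that an item opens a bin exactly when it fits in no existing bin.

*Stage 1.* As long as some bin has gap at least $\theta+\gamma$, require the next item to lie in $(\theta,\theta+\gamma]$. It enters an existing bin, and lowers
$$\sum_{\text{bins}}\lfloor\text{gap}/\theta\rfloor$$
by at least one. This sum is initially at most $K/\theta$. So after at most $K/\theta$ steps, every gap is less than $\theta+\gamma$.

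By the choice of $\gamma$ and $\theta$, we have $\theta+\gamma<x_0-2\gamma$. Thus no item larger than $x_0-2\gamma$ fits in any bin present at the end of this stage.

*Stage 2.* Require the next $r-1$ items to lie in $(x_0-\gamma/r,\ x_0]$. The first opens a bin. The others enter that same bin, since $(r-1)x_0\le1$ and they fit nowhere else. The resulting gap $g$ satisfies
$$m_0+x_0\le g<m_0+x_0+\gamma.$$
If $r=1$, this stage is empty and we set $g=1=m_0+x_0$.

*Stage 3.* Require the next item to lie in the interval $g-C$, which is contained in $(x_0-2\gamma,\ x_0+2\gamma)$. This item is smaller than $g$, and fits in none of the bins left by Stage 1. It therefore enters the bin of Stage 2, or opens a bin if $r=1$. In either case it leaves a gap in $C$.

The three stages take at most $R=\lceil K/\theta\rceil+r$ steps, and all the prescribed intervals lie in $(0,v]$. By (5), for large $i$, each requirement in the first two stages has conditional probability at least $\alpha\gamma/r$, a number that is at most one. The last requirement has conditional probability at least $\alpha|C|$. The lemma follows with $c=\alpha(\alpha\gamma/r)^R$. ∎

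## References

1. I. Adan, I. Kleiner, R. Righter and G. Weiss. FCFS parallel service systems and matching models. *Performance Evaluation* 127–128, 2018. arXiv:1805.04266; theorem numbers refer to this version.
2. S. Albers and M. Mitzenmacher. Average-case analyses of First Fit and Random Fit bin packing. *Random Structures & Algorithms* 16, 2000.
3. J. L. Bentley, D. S. Johnson, F. T. Leighton and C. C. McGeoch. An experimental study of bin packing. *Proc. 21st Allerton Conference*, 1983.
4. E. G. Coffman, C. Courcoubetis, M. R. Garey, D. S. Johnson, P. W. Shor, R. R. Weber and M. Yannakakis. Bin packing with discrete item sizes, Part I: Perfect packing theorems and the average case behavior of optimal packings. *SIAM Journal on Discrete Mathematics* 13, 2000.
5. E. G. Coffman, M. R. Garey and D. S. Johnson. Approximation algorithms for bin packing: a survey. In *Approximation Algorithms for NP-Hard Problems*, PWS, 1997.
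6. E. G. Coffman, D. S. Johnson, P. W. Shor and R. R. Weber. Markov chains, computer proofs, and average-case analysis of Best Fit bin packing. *Proc. 25th STOC*, 1993.
7. E. G. Coffman, D. S. Johnson, P. W. Shor and R. R. Weber. Bin packing with discrete item sizes, Part II: Tight bounds on First Fit. *Random Structures & Algorithms* 10, 1997.
8. G. Fayolle, V. A. Malyshev and M. V. Menshikov. *Topics in the Constructive Theory of Countable Markov Chains*. Cambridge University Press, 1995.
9. K. Gardner, S. Zbarsky, S. Doroudi, M. Harchol-Balter, E. Hyytiä and A. Scheller-Wolf. Queueing with redundant requests: exact analysis. *Queueing Systems* 83, 2016.
10. N. Karmarkar. Probabilistic analysis of some bin-packing problems. *Proc. 23rd FOCS*, 1982.
11. C. Kenyon and M. Mitzenmacher. Linear waste of Best Fit bin packing on skewed distributions. *Random Structures & Algorithms* 20, 2002.
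12. C. Kenyon, Y. Rabani and A. Sinclair. Biased random walks, Lyapunov functions, and stochastic analysis of Best Fit bin packing. *Journal of Algorithms* 27, 1998.
13. F. T. Leighton and P. W. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. *Combinatorica* 9, 1989.
14. R. Loulou. Probabilistic behaviour of optimal bin-packing solutions. *Operations Research Letters* 3, 1984.
15. P. W. Shor. The average-case analysis of some on-line algorithms for bin packing. *Combinatorica* 6, 1986.
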